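# Stratonovich equations with Lipschitz coefficients driven by additive functionals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a conservative diffusion associated with a symmetric Dirichlet form, and let $Z=u(X)$ with $u$ locally in the domain of the form. In general $Z$ is not a semimartingale. We show that the equation $dY=V_0(Y)\,dt+V(Y)\circ dZ$ generates a unique flow of homeomorphisms as soon as the vector fields are Lipschitz, and that the Wong–Zakai approximations converge to this flow. When $Z$ is a Brownian motion we also obtain pathwise uniqueness, without ellipticity. For nonsymmetric forms the threshold is two derivatives instead of one.

**Keywords:** additive functional; Dirichlet form; Lyons–Zheng decomposition; pathwise uniqueness; stochastic flow; Stratonovich equation; Wong–Zakai approximation

## 1. Introduction and main results

Itô's calculus has three basic components: an integral, a change of variables formula, and an existence and uniqueness theorem for equations with Lipschitz coefficients. For a Markov process $X$ associated with a Dirichlet form $(\mathcal E,\mathcal F)$, the first two have counterparts. If $u\in\mathcal F$, Fukushima's decomposition [10] writes $u(X_t)-u(X_0)$ as the sum of a martingale $M^u$ and an additive functional $N^u$ of zero energy. Nakao [18] integrated $f(X)$ against $N^u$. His integral was extended by Chen *et al.* [2], and then to nonsymmetric forms by Walsh [25], together with an Itô formula. In these works the integrand is a function of the present position of $X$, which the solution of a differential equation is not. This paper supplies the third component.

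Let $E$ be a locally compact separable metric space, $m$ a Radon measure of full support, and $(\mathcal E,\mathcal F)$ a regular Dirichlet form on $L^2(E;m)$, possibly nonsymmetric. We assume that $X$ and its dual are conservative and have continuous paths. Probabilities refer to $\mathbf P_\mu$, where $\mu$ is a probability measure equivalent to $m$. Take $u\in\mathcal F_{loc}^k$ quasi-continuous and put $Z=u(X)$. Given vector fields $\mathbf V=(V_0,\dots,V_k)$ on $\mathbb R^d$, write $V(y)z=\sum_{i=1}^kV_i(y)z^i$ and consider
$$dY_t=V_0(Y_t)\,dt+V(Y_t)\circ dZ_t,\qquad Y_0=y. \tag{1.1}$$
For $h=1/n$ put $t_j=jh$ and $\Delta_jF=F_{t_{j+1}}-F_{t_j}$. We read (1.1) as
$$Y_t=y+\int_0^tV_0(Y_s)\,ds+\lim_{h\to0}\sum_{t_{j+1}\le t}\frac{V(Y_{t_j})+V(Y_{t_{j+1}})}2\,\Delta_jZ, \tag{1.2}$$
with a limit in probability for each $t$. Let $Z^h$ be the linear interpolation of $Z$ at the times $t_j$. The *Wong–Zakai approximation* $\phi^h_t$ [26] is the flow of the ordinary differential equation obtained by replacing $Z$ with $Z^h$. It is well defined for Lipschitz fields.

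The existing approach to (1.1) is through rough paths [16]. It was carried out by Bass, Hambly and Lyons [1] for a class of reversible processes, and by Lejay [15] and Friz and Victoir [7] for divergence form operators. It requires two derivatives of $V$. Davie [5] showed that rough equations driven by Brownian motion can have several solutions when $V$ is only $C^{1,\beta}$, $\beta<1$.

The Lipschitz case is not covered by the classical theory even when $Z$ is a Brownian motion. The Itô form of (1.1) contains the drift $\frac12\sum_i DV_i\,V_i$, which that theory requires to be Lipschitz [11]. This can be avoided for nondegenerate noise [24], for one driving process [22], and in dimension one [20]. For irregular coefficients there are also theories for random kernels or for almost every initial point, due to Le Jan and Raimond [14] and Le Bris and Lions [13]. To our knowledge, uniqueness from a given point was not known for general degenerate equations, even with $C^1_b$ fields.

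To state our result we need a definition. A *regular flow* is a random family $(\phi_t)_{t\ge0}$ of homeomorphisms of $\mathbb R^d$, with $\phi_0=\mathrm{id}$ and $\phi_t^{\pm1}(y)$ continuous in $(t,y)$, such that:

- $\phi_{s,t}:=\phi_t\circ\phi_s^{-1}$ is measurable with respect to the completion of $\sigma(X_r,\ s\le r\le t)$;
- for some $\alpha>0$, the maps $\phi_t^{\pm1}$ are locally $\alpha$-Hölder, locally uniformly in $t$.

It *solves* (1.1) if, for every $y$, the process $Y=\phi_\cdot(y)$ satisfies (1.2) and its quadratic sums $\sum_{t_j\le t}|\Delta_jY|^2$ are bounded in probability as $h\to0$.

**Theorem 1.1.** *Suppose that $\mathcal E$ is symmetric and that $V_0,\dots,V_k$ are Lipschitz. Then there is a unique regular flow $\phi$ which solves (1.1). Moreover:*

*(i) $\phi^h\to\phi$ and $(\phi^h)^{-1}\to\phi^{-1}$ in probability, locally uniformly in $(t,y)$.*

*(ii) Almost surely, $\phi_t^{\pm1}$ is bounded in $W^{1,q}_{loc}$ for every $q<\infty$, locally uniformly in $t$. In particular, every Hölder exponent $\alpha<1$ is allowed.*

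*(iii) If $\mathbf V^n\to\mathbf V$ pointwise with bounded Lipschitz constants, the corresponding flows converge as in (i).*

No heat kernel estimate or carré du champ is assumed. The theorem applies to symmetric divergence form operators with measurable coefficients and to diffusions on fractals. The Lipschitz condition cannot be replaced by a Hölder condition, since uniqueness then fails for ordinary differential equations.

For Brownian motion, uniqueness holds among individual solutions as well as among flows.

**Theorem 1.2.** *Let $Z=W$ be a Brownian motion of some filtered probability space, and let $V_0,\dots,V_k$ be Lipschitz. For every $y$, the process $\phi_\cdot(y)$ is the only continuous semimartingale satisfying (1.2).*

Thus Stratonovich equations are strongly well posed under the same hypothesis as Itô equations, and the Wong–Zakai theorem holds under that hypothesis. If the $V_i$ are also $C^1$, this gives pathwise uniqueness for the Itô equation with diffusion matrix $V$ and the merely continuous drift $V_0+\frac12\sum_iDV_i\,V_i$.

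Symmetry is responsible for the gain of one derivative.

**Proposition 1.3.** *Let $0<\beta<1$.*

*(i) For every form as above, symmetric or not, and all fields in $C_b^{2,\beta}$, the flows $\phi^h$ converge uniformly in probability on bounded time intervals.*

*(ii) There are a uniformly elliptic nonsymmetric form on $\mathbb R^2$ and fields in $C_b^{1,\beta}$ such that, for $Z=X$, no subsequence of $\phi^h$ converges locally uniformly in probability.*

We do not treat jumps, and the starting point of $X$ is $m$-typical. The initial point $y$ is arbitrary.

The main step is an estimate for the derivative of the flow which involves only the Lipschitz constant. We lift the flow to the cotangent bundle, where it preserves Lebesgue measure. The logarithm of the length of a covector then splits into forward and backward martingales, and no derivative of $DV$ appears. This use of time reversal comes from Lyons and Zheng [17] and Takeda [23]. The separation of even and odd steps comes from Naor, Peres, Schramm and Sheffield [19].

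Section 2 contains preliminaries and proves Proposition 1.3(i). Section 3 gives the estimates for the approximating flows. Theorem 1.1 is proved in Section 4, and the remaining statements in Section 5.

## 2. Preliminaries

Fix an even integer $T$. Processes are considered on $[0,T]$, and $z_j=\Delta_jZ$. A family of random variables is called *tight* if it is bounded in probability.

The time reversal $r_T$ maps $\mathbf P_m$ to the law $\hat{\mathbf P}_m$ of the dual process. We call $\bar M$ a *backward martingale* if $t\mapsto\bar M_T-\bar M_{T-t}$ is a martingale for the reversed filtration under $\hat{\mathbf P}_\mu\circ r_T^{-1}$. The corresponding Itô integral, which uses right endpoints, is written $\int H\,\bar d\bar M$. The probabilities $\mathbf P_\mu$ and $\hat{\mathbf P}_\mu\circ r_T^{-1}$ are equivalent, so tightness and convergence in probability may be checked under either one. We take $\mu$ with bounded density.

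For $u\in\mathcal F^k$, Walsh's extension of the Lyons–Zheng decomposition [25, Lemmas 4.4 and 4.6] gives
$$Z_t-Z_0=M_t+\bar M_t+A_t. \tag{2.1}$$
Here $M$ and $\bar M$ are continuous square integrable forward and backward martingales, and $A$ is absolutely continuous. By localization, $\sum_j|z_j|^2$ is tight for every $u\in\mathcal F^k_{loc}$.

If $\mathcal E$ is symmetric, (2.1) holds for $u\in\mathcal F_{loc}^k$ with local martingales, $A=0$ and $M=\frac12M^u$; see [10, Section 5.7]. In this case
$$N:=\bar M-M=N^u,\qquad \sum_j|\Delta_jN|^2\to0\quad\text{in probability}. \tag{2.2}$$

We shall substitute random parameters into stochastic integrals. Put $|F|_h=\sup_t|F_t|+(\sum_j|\Delta_jF|^2)^{1/2}$.

**Lemma 2.1.** *Let $M$ be a continuous local martingale. Let $H^n_s(w)$ be predictable processes indexed by $w$ in a Euclidean ball, with $\sup_s\|H^n_s\|_{C^\alpha}$ tight. Let $I^n(w)=\int H^n(w)\,dM$, and let $h_n$ be any meshes.*

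*(i) The maps $w\mapsto I^n(w)$ have versions whose $C^{\alpha/2}$ norms, relative to $|\cdot|_{h_n}$, are tight.*

*(ii) If also $\sup_{s,w}|H^n_s(w)|\to0$ in probability, then $\sup_w|I^n(w)|_{h_n}\to0$ in probability.*

*The same holds for backward integrals.*

**Proof.** Stop $M$ when its bracket reaches a large constant $L$, and replace $H^n_s$ by $0$ when its norm exceeds $L$. This changes the integrals only on an event of uniformly small probability. The Burkholder–Davis–Gundy inequalities, in continuous time and on the grid, then bound every moment of $|I^n(w)|_{h_n}$ and of $|I^n(w)-I^n(w')|_{h_n}/|w-w'|^\alpha$, uniformly in $n,w,w'$. Kolmogorov's criterion gives (i). In (ii) the convergence holds for each $w$, and (i) makes it uniform. ∎

The next lemma contains Proposition 1.3(i). Its proof follows the method of Deuschel, Orenshtein and Perkowski [6], and uses the following fact from [6] and [9]. Suppose that $F^n$ are adapted sequences with tight $p$-variation, $p>2$, and that $M^n$ are discrete martingales bounded in $L^2$. Then the arrays $\sum_{a\le j<b}(F^n_j-F^n_a)\otimes(M^n_{j+1}-M^n_j)$ have tight $p'/2$-variation for every $p'>p$.

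**Lemma 2.2.** *For fields in $C_b^{2,\beta}$, the flows $\phi^h$ converge in probability, uniformly on $[0,T]\times\mathbb R^d$. The Lipschitz constants of $(\phi^h_{s,t})^{\pm1}$, maximized over $s\le t\le T$, are tight.*

**Proof.** We may assume that $u\in\mathcal F^k$. By (2.1) and Lépingle's inequality, $Z$, $M$ and $\bar M$ have finite $p$-variation for every $p>2$. Twice the area of $Z^h$ between $t_a$ and $t_b$ equals, with sums over $a\le j<b$,
$$\begin{aligned}\sum(Z_{t_j}-Z_{t_a})\wedge z_j={}&\sum(Z_{t_j}-Z_{t_a})\wedge(\Delta_jM+\Delta_jA)+\sum(Z_{t_{j+1}}-Z_{t_b})\wedge\Delta_j\bar M\\&+(Z_{t_b}-Z_{t_a})\wedge(\bar M_{t_b}-\bar M_{t_a})-\sum z_j\wedge\Delta_j\bar M.\end{aligned}$$
The two martingale transforms have tight $p/2$-variation by the fact just quoted. The product term is controlled by Hölder's inequality. The other terms have tight $1$-variation.

For $a=0$, the right-hand side converges in probability, uniformly in $t_b$. Indeed, its terms are Riemann sums for forward and backward Itô integrals, for a Stieltjes integral, and for a bracket. The last sum converges because Fukushima's decomposition for the dual process writes $Z$ as a backward martingale plus a process whose quadratic sums tend to zero.

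The step-two lifts of $Z^h$ therefore converge uniformly and are tight in $p$-variation for every $p>2$. By interpolation they converge in $p$-variation, and so do the lifts of $(t,Z^h)$. For $p<2+\beta$, the solution of a rough differential equation with $C_b^{2,\beta}$ fields is Lipschitz in the initial point and in the driving path, uniformly on bounded sets of paths [8, Chapters 8–10]. Applying this to the path and to its reversal proves the lemma. ∎

## 3. Estimates for the approximating flows

In this section $\mathcal E$ is symmetric. Fix an open ball $B\subset\mathbb R^d$ and a constant $\Lambda$. Let $\mathcal V$ be the set of systems $\mathbf V$ which vanish outside $B$ and for which $V_0$ and $V(\cdot)z$, $|z|\le1$, are $\Lambda$-Lipschitz. The time-one map of a field $U$ is denoted by $e^U$.

We first study a splitting scheme. Put $\ell=T/(2h)$, $\psi_0=\mathrm{id}$ and
$$\psi_{j+1}=e^{2hV_0}\circ e^{Vz_{2j+1}}\circ e^{Vz_{2j}}\circ\psi_j,\qquad 0\le j<\ell.$$

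### 3.1. The derivative of the flow

**Proposition 3.1.** *Let $K\subset E$ be compact, $R>0$ and*
$$G=\Big\{X_0\in K,\ X_T\in K,\ \sum_j|z_j|^2\le R\Big\}.$$
*For every $q\ge1$ and every smooth $\mathbf V\in\mathcal V$,*
$$\mathbf E_m\Big[1_G\int_B\max_{j\le\ell}\big(\|D\psi_j(y)\|+\|D\psi_j(y)^{-1}\|\big)^q\,dy\Big]\le C,$$
*where $C$ depends only on $q,m(K),R,T,\Lambda$ and $B$.*

**Proof.** Let $\nu$ be Lebesgue measure on $B\times(\mathbb R^d\setminus\{0\})$. A diffeomorphism $S$ of $B$ has the lift
$$\tilde S(y,p)=\big(S(y),(DS(y)^{\top})^{-1}p\big).$$
Lifting respects composition, and $\tilde S$ preserves $\nu$. Let $L_z$ be the lift of $e^{Vz}$, and put $\Psi(y,p)=\log|p|$. Then
$$L_{-z}=L_z^{-1},\qquad |\Psi\circ L_z-\Psi|\le\Lambda|z|.$$
The lift of $e^{2hV_0}$ changes $\Psi$ by at most $2h\Lambda$.

We work under $Q=\mathbf P_m\otimes\nu(d\xi_0)$. Put $\xi_j=\tilde\psi_j(\xi_0)$ and $\eta_j=L_{z_{2j}}\xi_j$. Thus $\eta_j$ is the state in the middle of the $j$th pair of steps. Define
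$$a(x,x',\eta)=\Psi(L_{u(x')-u(x)}\eta)-\Psi(\eta),$$
$$a_j^+=a(X_{t_{2j+1}},X_{t_{2j+2}},\eta_j),\qquad a_j^-=a(X_{t_{2j+1}},X_{t_{2j}},\eta_j).$$
Since $a_j^-=\Psi(\xi_j)-\Psi(\eta_j)$, we have on $G$
$$\Big|\Psi(\xi_j)-\Psi(\xi_0)-\sum_{i<j}(a_i^+-a_i^-)\Big|\le\Lambda T,\qquad \sum_i\big((a_i^+)^2+(a_i^-)^2\big)\le\Lambda^2R. \tag{3.1}$$

For real $\theta$, let
$$\gamma_\theta(x,\eta)=\log\mathbf E_x\exp\big(\theta a-\tfrac12\theta^2a^2\big),\qquad a=a(x,X_h,\eta).$$
From $\cosh s\le e^{s^2/2}$ we get $e^{\gamma_\theta}+e^{\gamma_{-\theta}}\le2$, and hence
$$\gamma_\theta+\gamma_{-\theta}\le0. \tag{3.2}$$
With $\gamma_{\theta,i}=\gamma_\theta(X_{t_{2i+1}},\eta_i)$, put
$$F_j^\theta=\sum_{i<j}\big(\theta a_i^+-\tfrac12\theta^2(a_i^+)^2-\gamma_{\theta,i}\big),\qquad \bar F_j^\theta=\sum_{j\le i<\ell}\big(\theta a_i^--\tfrac12\theta^2(a_i^-)^2-\gamma_{\theta,i}\big).$$
Given $(X_0,\xi_0)$, the sequence $\exp F_j^\theta$ is a martingale starting from $1$.

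For each path of $X$, the map $\xi_0\mapsto\xi_\ell$ preserves $\nu$. Hence also $Q=\mathbf P_m\otimes\nu(d\xi_\ell)$. The state $\eta_i$ is a function of $\xi_\ell$ and of $X_{t_{2i+1}},\dots,X_T$. Given these variables, $X_{t_{2i}}$ has by symmetry the law of $X_h$ started from $X_{t_{2i+1}}$. So, given $(X_T,\xi_\ell)$, the sequence $\exp\bar F_j^\theta$, $j=\ell,\ell-1,\dots,0$, is also a martingale starting from $1$.

Let $A_r=B\times\{0<|p|\le e^r\}$, so that $\nu(A_r)=\nu(A_0)e^{dr}$. By Doob's inequality, each of the events
$$\{X_0\in K,\ \xi_0\in A_r,\ \max_jF_j^\theta\ge\lambda\},\qquad \{X_T\in K,\ \xi_\ell\in A_r,\ \max_j\bar F_j^\theta\ge\lambda\}$$
has $Q$-measure at most $m(K)\nu(A_0)e^{dr-\lambda}$. Moreover, (3.1) and (3.2) give on $G$
$$\theta\sum_{i<j}(a_i^+-a_i^-)\le F_j^\theta+\bar F_0^{-\theta}+\bar F_j^\theta+\theta^2\Lambda^2R. \tag{3.3}$$

Put $\Gamma=\max_j|\Psi(\xi_j)-\Psi(\xi_0)|$, and take $\theta>0$ and an integer $r\ge0$. On the event
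$$G\cap\{\xi_0\in A_0,\ r\le\Gamma<r+1\}$$
we have $\xi_\ell\in A_{r+1}$. By (3.1), and by (3.3) for $\theta$ or for $-\theta$, one of the four maxima $\max F^{\pm\theta}$, $\max\bar F^{\pm\theta}$ is at least
$$\lambda=\tfrac13\big(\theta(r-\Lambda T)-\theta^2\Lambda^2R\big).$$
This event therefore has measure at most $4m(K)\nu(A_0)e^{d(r+1)-\lambda}$. Taking $\theta$ large and summing over $r$, we obtain for every $q'$
$$\int 1_G\,1_{\{\xi_0\in A_0\}}\,e^{q'\Gamma}\,dQ\le C. \tag{3.4}$$

It remains to pass from covectors to matrices. The variable $\Gamma$ depends on $p$ only through its direction. Write $\langle\cdot\rangle$ for the average over $|p|=1$. For every invertible matrix $P$,
$$\|P\|\le c\,\langle|Pp|\rangle,\qquad |\det P|^{-1}=\langle|Pp|^{-d}\rangle,\qquad \|P^{-1}\|\le\|P\|^{d-1}|\det P|^{-1}.$$
For $P=(D\psi_j(y)^\top)^{-1}$ and $|p|=1$ we have $e^{-\Gamma}\le|Pp|\le e^\Gamma$. Hence $\|P\|+\|P^{-1}\|\le c\,\langle e^{2d\Gamma}\rangle$. Jensen's inequality and (3.4) finish the proof. ∎

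### 3.2. Dependence on the initial point and on the fields

Let $[f]_\alpha$ denote the Hölder seminorm on $\bar B$.

**Corollary 3.2.** *Let $q<\infty$ and $0<\alpha<1$. The following variables are tight, uniformly in $h$ and in $\mathbf V\ne\mathbf V'\in\mathcal V$:*

*(i) $\max_j\|\psi_j^{\pm1}\|_{W^{1,q}(B)}$ and $\max_j[\psi_j^{\pm1}]_\alpha$;*

*(ii) $\|\mathbf V-\mathbf V'\|_\infty^{-\alpha}\,\max_j\|\psi_j^{\mathbf V}-\psi_j^{\mathbf V'}\|_\infty$.*

**Proof.** The probability of $G$ is close to $1$, uniformly in $h$, when $K$ and $R$ are large. For smooth fields, the Sobolev bound follows from Proposition 3.1, with a change of variables for the inverse maps. For Lipschitz fields we mollify, enlarging $B$ slightly. At fixed $h$ the maps $\psi_j^{\pm1}$ converge uniformly, and the Sobolev norms are lower semicontinuous. Morrey's inequality then gives the Hölder bound.

For (ii) we may assume that $\varepsilon=\|\mathbf V-\mathbf V'\|_\infty\le1$. Let $\chi$ be a Lipschitz cutoff equal to $1$ on $[-1,1]$. On $\mathbb R^{d+1}$ consider the fields
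$$(y,s)\longmapsto\Big(\chi(s)\big[V_i(y)+\min(|s|/\varepsilon,1)\,(V_i'-V_i)(y)\big],\ 0\Big).$$
Their supports and Lipschitz constants are bounded in terms of $B$ and $\Lambda$. Their splitting scheme is $\psi^{\mathbf V}$ on $\{s=0\}$ and $\psi^{\mathbf V'}$ on $\{s=\varepsilon\}$. Apply (i) in dimension $d+1$. ∎

### 3.3. Comparison with the Wong–Zakai approximation

**Lemma 3.3.** *For $\mathbf V\in\mathcal V$, $\ \sup_t\|\phi^h_t-\psi_{\lfloor t/2h\rfloor}\|_\infty\to0$ in probability.*

**Proof.** Let $U,U'$ be fields whose sup norms and Lipschitz constants are at most $b$ and $b'$ respectively. By Gronwall's lemma, each of $e^{U+U'}$, $e^U\circ e^{U'}$ and $e^{U'}\circ e^U$ differs from $e^U+e^{U'}-\mathrm{id}$ by at most $2bb'e^{b+b'}$. On $\{\sum|z_j|^2\le R\}$ it follows that
$$\|\phi^h_{t_{2i},t_{2i+2}}-\psi_{i+1}\circ\psi_i^{-1}\|_\infty\le e_i:=Ch(|z_{2i}|+|z_{2i+1}|).$$
With $y_i=\phi^h_{t_{2i}}(y)$ we have the telescoping identity
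$$y_j-\psi_j(y)=\sum_{i<j}\Big(\psi_j\psi_{i+1}^{-1}(y_{i+1})-\psi_j\psi_{i+1}^{-1}\big(\psi_{i+1}\psi_i^{-1}y_i\big)\Big). \tag{3.5}$$
By Corollary 3.2, $\max_{i,j}[\psi_j\psi_i^{-1}]_{3/4}$ is tight. Hölder's inequality gives $\sum_ie_i^{3/4}\le Ch^{1/8}$. This proves the assertion at the times $t_{2j}$. Between these times $\phi^h$ moves by at most $C(h+\max_j|z_j|)$, which tends to $0$. ∎

## 4. Proof of Theorem 1.1

**Step 1: convergence for compactly supported fields.** Let $\mathbf V\in\mathcal V$, and let $\mathbf V^\varepsilon$ be its mollifications. Lemma 3.3, applied to both systems, and Corollary 3.2(ii) show that $\phi^{h,\mathbf V}$ and $\phi^{h,\mathbf V^\varepsilon}$ are uniformly close in probability when $\varepsilon$ and then $h$ are small. The latter flows converge by Lemma 2.2. So $\phi^h$ is Cauchy in probability for the uniform norm. Call its limit $\phi$.

For homeomorphisms $f,g$ of $\bar B$,
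$$\|f^{-1}-g^{-1}\|_\infty\le[f^{-1}]_\alpha\,\|f-g\|_\infty^\alpha.$$
Using this with $f=\psi_j$, we see that the inverses also converge. Thus $\phi_t$ is a homeomorphism and $\phi_t^{\pm1}$ is jointly continuous. By lower semicontinuity, the bounds of Corollary 3.2 hold for $\phi$, with $\sup_t$ in place of $\max_j$.

Finally, $\phi_{s,t}$ is the limit of $\phi^h_{s_h,t_h}$, where $[s_h,t_h]$ is the largest grid interval in $[s,t]$. This gives the required measurability. So $\phi$ is a regular flow satisfying (i) and (ii), and it depends continuously on $\mathbf V\in\mathcal V$.

**Step 2: general Lipschitz fields.** Let $\iota:\mathbb R^d\to S^d$ be the inverse stereographic projection. The field $D\iota\,V_i$ is $O((1+|y|)^{-1})$, and its derivative in $y$ is $O((1+|y|)^{-2})$. It therefore defines a Lipschitz field on $S^d$ which vanishes at the pole. Extend it radially, with a cutoff, to a compactly supported Lipschitz field on $\mathbb R^{d+1}$.

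The flow given by Step 1 preserves the sphere and fixes the pole. Projecting back gives a flow of homeomorphisms of $\mathbb R^d$, and proves (i). It also proves (iii), since under the hypothesis of (iii) the fields on the sphere converge uniformly.

Trajectories issued from a compact set are bounded on $[0,T]$. With probability close to $1$, they therefore coincide with those of a compactly supported truncation of $\mathbf V$. This proves (ii), and reduces the verification of (1.2) to compactly supported fields.

**Step 3: the equation.** For any matrices $v_j$, (2.1) and (2.2) give
$$\frac{v_j+v_{j+1}}2\,z_j=v_j\,\Delta_jM+v_{j+1}\,\Delta_j\bar M-\frac12(v_{j+1}-v_j)\,\Delta_jN. \tag{4.1}$$
For any regular flow $\phi$, and $Y=\phi_\cdot(y)$, define
$$I_t=\int_0^tV(Y_s)\,dM_s,\qquad \bar I_t=\Big[\int_0^tV\big(\phi_{s,T}^{-1}(w)\big)\,\bar d\bar M_s\Big]_{w=Y_T}.$$
The second integrand is backward adapted and locally Hölder in $w$, so Lemma 2.1 applies. We claim that $\phi$ solves (1.1) if and only if, for every $y$,
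$$Y_t=y+\int_0^tV_0(Y_s)\,ds+I_t+\bar I_t. \tag{4.2}$$
Take $v_j=V(Y_{t_j})$ in (4.1) and sum. By Lemma 2.1(ii), the first two sums converge to $I$ and $\bar I$. The third tends to $0$ by (2.2), provided that the quadratic sums of $Y$ are tight. Since (4.2) implies this tightness, by Lemma 2.1(i), the claim follows.

We now check (4.2) for the flow of Step 1. Suppose first that $\mathbf V$ is smooth, and put $Y^h=\phi^h_\cdot(y)$ and $v_j=V(Y^h_{t_j})$. Taylor's formula gives
$$\Delta_jY^h=hV_0(Y^h_{t_j})+\frac{v_j+v_{j+1}}2\,z_j+O\big(|z_j|^3+h|z_j|+h^2\big).$$
The sum of the errors tends to $0$. Also $|v_{j+1}-v_j|\le C(h+|z_j|)$, so the last term of (4.1) has a negligible sum. For the other two terms we use Lemmas 2.1 and 2.2, writing $Y^h_{t_{j+1}}=(\phi^h_{t_{j+1},T})^{-1}(w)$ with $w=Y_T^h$. This gives (4.2).

For Lipschitz $\mathbf V$, apply this to $\mathbf V^\varepsilon$. By Step 1 the integrands converge uniformly and have tight Hölder norms. Lemma 2.1(ii) gives (4.2) in the limit.

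**Step 4: uniqueness.** Let $\phi,\phi'$ be regular flows solving (1.1). Put
$$Y=\phi_\cdot(y),\qquad Y'=\phi'_\cdot(y),\qquad D=Y-Y',\qquad \delta=V(Y)-V(Y').$$
By (4.2),
$$D=\int\big(V_0(Y)-V_0(Y')\big)\,ds+J+\bar J,$$
where $J=\int\delta\,dM$ and $\bar J=\int\delta\,\bar d\bar M$. Backward integrals are now defined by substituting $(w,w')=(Y_T,Y_T')$.

By Lemma 2.1(ii), the sequences $\Delta_jJ-\delta_{t_j}\Delta_jM$ and $\Delta_j\bar J-\delta_{t_{j+1}}\Delta_j\bar M$ tend to $0$ in $\ell^2$, in probability. By (2.2) and the continuity of $\delta$, it follows that
$$\sum_j|\Delta_j(\bar J-J)|^2\to0. \tag{4.3}$$

As in Crippa and De Lellis [3], we use a logarithmic test function, $\Phi(x)=\log(1+|x|^2/\varepsilon^2)$. With $g_j=\nabla\Phi(D_{t_j})$,
$$\Delta_j\Phi(D)=\tfrac12(g_j+g_{j+1})\cdot\Delta_jD+O(|\Delta_jD|^3).$$
Use the identity (4.1) with $J,\bar J$ in place of $M,\bar M$, then (4.3) and Lemma 2.1(ii). Letting $h\to0$, we obtain
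$$\Phi(D_t)=\int_0^t\nabla\Phi(D)\cdot\big(V_0(Y)-V_0(Y')\big)\,ds+\int_0^t\kappa(Y,Y')\,dM+\Theta_t(Y_T,Y_T'), \tag{4.4}$$
where
$$\kappa(x,x')=\nabla\Phi(x-x')^\top\big(V(x)-V(x')\big),\qquad \Theta_t(w,w')=\int_0^t\kappa\big(\phi_{s,T}^{-1}w,\ {\phi'}_{s,T}^{-1}w'\big)\,\bar d\bar M_s.$$

The function $\kappa$ is bounded independently of $\varepsilon$ and is $C/\varepsilon$-Lipschitz. The first two terms of (4.4) are therefore tight as $\varepsilon\to0$.

For the third, restrict $(w,w')$ to a large ball and stop $\bar M$ so that its bracket is bounded. Each $\Theta_t(w,w')$ then has a Gaussian tail, uniformly in $\varepsilon$. Let $\alpha$ be a Hölder exponent of both backward flows. An $\varepsilon^{2/\alpha}$-net of the ball has $O(\varepsilon^{-c})$ points, so the maximum of $|\Theta_t|$ over the net is $O(\sqrt{\log(1/\varepsilon)})$ in probability. Lemma 2.1(i), applied to $\varepsilon\Theta$, shows that the error made in passing to the net is tight.

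Hence
$$\frac{\log(1+|D_t|^2/\varepsilon^2)}{\log(1/\varepsilon)}\to0\quad\text{in probability}.$$
On $\{D_t\ne0\}$ this ratio tends to $2$. So $D_t=0$ almost surely, and $\phi=\phi'$ by continuity. ∎

## 5. Proof of Theorem 1.2 and Proposition 1.3(ii)

**Proof of Theorem 1.2.** Theorem 1.1 applies to Brownian motion. Since $\phi^h$ depends only on increments, it applies from a fixed starting point.

For compactly supported fields, $\phi_\cdot(y)$ is the limit of the classical solutions for $\mathbf V^\varepsilon$, whose Itô drifts are uniformly bounded. It is therefore a semimartingale. The general case follows by localization.

Let $Y$ be any continuous semimartingale satisfying (1.2). For a dyadic interval $\mathcal I$ and the mesh $\sigma=2^{-n}$, put
$$S^n(\mathcal I)=\sum_{[t_j,t_{j+1}]\subset\mathcal I}\ \sum_{i=1}^k\Delta_j\big(V_i(Y)\big)\,\Delta_jW^i.$$
Equation (1.2) reads
$$Y=y+\int V_0(Y)\,ds+\int V(Y)\,dW+\tfrac12C,$$
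where the increment $C(\mathcal I)$ is the limit of $S^n(\mathcal I)$. By the Cauchy–Schwarz inequality,
$$|C_t-C_s|\le c\,(\langle Y\rangle_t-\langle Y\rangle_s)^{1/2}(t-s)^{1/2}.$$
Thus $C$ has finite variation, $d\langle Y\rangle=|V(Y)|^2dt$, and $|\dot C|\le c(1+|Y|)$. All moments of $\sup_{t\le T}|Y_t|$ are consequently finite, and
$$\|Y_t-Y_s\|_4\le c(t-s)^{1/2},\qquad \|Y_t-Y_s-V(Y_s)(W_t-W_s)\|_4\le c(t-s). \tag{5.1}$$

*A rate for $S^n$.* We argue in the manner of the stochastic sewing lemma [12]. Put $L=2^{\lfloor n/4\rfloor}$ and $\tau=L\sigma\le\sigma^{3/4}$. For a dyadic interval $\mathcal I=[s,s+\tau]$, let $\rho(\mathcal I)=S^{n+1}(\mathcal I)-S^n(\mathcal I)$. By (5.1), $\|\rho(\mathcal I)\|_2\le c\tau$. Replacing $Y_t$ by $Y_s+V(Y_s)(W_t-W_s)$ changes $\rho(\mathcal I)$ by at most $cL\tau\sigma^{1/2}$ in $L^2$.

Let $p_r$ be the heat kernel on $\mathbb R^k$, and set
$$f_i(w)=V_i\big(Y_s+V(Y_s)w\big),\qquad \omega(r)=\int\sum_i\partial_if_i(w)\,p_r(w)\,dw.$$
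Since $\|\partial_rp_r\|_1\le c/r$, we have $|\omega'(r)|\le c(1+|Y_s|)/r$. After the replacement, Gaussian integration by parts shows that the conditional mean of $S^n(\mathcal I)$ given $\mathcal F_s$ is $\sigma\sum_{j=1}^L\omega(j\sigma)$. That of $\rho(\mathcal I)$ is therefore
$$\frac\sigma2\sum_{j=1}^L\Big(\omega\big((j-\tfrac12)\sigma\big)-\omega(j\sigma)\Big),$$
whose modulus is at most $c(1+|Y_s|)\sigma\log(2L)$. Hence
$$\big\|\mathbf E[\rho(\mathcal I)\mid\mathcal F_s]\big\|_2\le c\big(\sigma\log(2L)+L\tau\sigma^{1/2}\big)\le c\,\tau\sigma^{1/5}.$$

Now let $\mathcal I$ be a dyadic interval of length $h\ge\sigma$. If $h\ge\tau$, cut it into intervals of length $\tau$ and use the orthogonality of martingale differences. This gives
$$\|S^{n+1}(\mathcal I)-S^n(\mathcal I)\|_2\le c\big(h\sigma^{1/5}+\sqrt{h\tau}\big).$$
If $h<\tau$, the same bound follows from the trivial bound $ch$. Summing over the finer meshes, we obtain
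$$\|C(\mathcal I)-S^n(\mathcal I)\|_2\le c\big(h\sigma^{1/5}+h^{1/2}\sigma^{3/8}\big). \tag{5.2}$$

*Comparison with the flow.* Let $\mathcal I=[s,s+h]$ be dyadic with $h=4^{-l}$, and put $Y'_t=\phi_{s,t}(Y_s)$. The flow after time $s$ is that of the shifted Brownian motion, which is independent of $\mathcal F_s$. So $Y'$ is also a solution, and it satisfies (5.1) and (5.2) with constants independent of $s\le T$.

By (5.1), $\|Y_t-Y_t'\|_4\le ch$ on $\mathcal I$. The sums $S^n(\mathcal I)$ for $Y$ and $Y'$ thus differ by at most $ch^2\sigma^{-1/2}$ in $L^2$. The two Itô integrals differ by at most $ch^{3/2}$, and the integrals of $V_0$ by at most $ch^2$. Choosing $\sigma=h^{3/2}$ in (5.2) gives
$$\|Y_{s+h}-\phi_{s,s+h}(Y_s)\|_2\le c\,h^{17/16}.$$

We conclude with the Hölder flow argument used by Shaposhnikov [21] for Davie's uniqueness theorem [4]. Take $16/17<\alpha<1$. By Theorem 1.1(ii), the maps $\phi_{s,t}$, $s\le t\le T$, are uniformly $\alpha$-Hölder on bounded sets. Telescoping as in (3.5) gives, at every grid time $t$,
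$$|Y_t-\phi_t(y)|\le\Xi\sum_j\big|Y_{t_{j+1}}-\phi_{t_j,t_{j+1}}(Y_{t_j})\big|^\alpha,$$
where $\Xi$ is a finite random variable independent of $h$. The sum has expectation at most $ch^{17\alpha/16-1}$, which tends to $0$. Hence $Y=\phi_\cdot(y)$. ∎

**Proof of Proposition 1.3(ii).** Choose $0<\gamma<1-\beta$, and put $H(x)=\sum_{l\ge1}2^{-l\gamma}\cos(2^lx)$. On $H^1(\mathbb R^2)$ define
$$\mathcal E(v,g)=\int\Big(\tfrac12\partial_1v\,\partial_1g+H(x_1)\,\partial_1v\,\partial_2g+\tfrac12\big(1+H(x_1)^2\big)\,\partial_2v\,\partial_2g\Big)dx.$$
The coefficients are bounded and uniformly elliptic, so our standing assumptions hold. The coordinate functions are harmonic for this form. Thus $X$ is a martingale, with
$$d\langle X^1\rangle=dt,\qquad d\langle X^1,X^2\rangle=H(X^1)\,dt,\qquad d\langle X^2\rangle=\big(1+H(X^1)^2\big)dt.$$

Take $\chi\ge0$ smooth, supported in $(1/2,2)$, with $\sum_{n\in\mathbb Z}\chi(2^ny)=1$ for $y>0$. Set
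$$f(x,y)=\sum_{n\ge1}\chi(2^ny)\,2^{-n(1+\beta)}\sin(2^nx),\qquad V_0=0,\quad V_1=(1,0),\quad V_2=(0,f).$$
The $n$th term has $C^1$ norm $O(2^{-n\beta})$ and $C^2$ norm $O(2^{n(1-\beta)})$. So $f\in C_b^{1,\beta}$.

Start the equation from $(X_0^1,y)$. If $y=0$, the second coordinate of every approximation is identically $0$. On $\{y>0\}$ the fields are smooth. There the Wong–Zakai theorem for continuous martingales [8, Chapters 14 and 17] applies, up to the exit time of any strip $\eta<y<\delta$ with $\eta>0$. The limit is the Stratonovich solution $(X^1,Y)$, whose generator is
$$\mathcal L=\tfrac12\partial_x^2+Hf\,\partial_x\partial_y+\tfrac12(1+H^2)(f\partial_y)^2+\tfrac12Hf_x\,\partial_y.$$

Multiplying the two series gives $\frac12Hf_x=b(y)+\varrho(x,y)$, where
$$b(y)=\tfrac14\sum_{n\ge1}\chi(2^ny)\,2^{-n(\beta+\gamma)}\ge c\,y^{\beta+\gamma}\qquad(0<y\le1/2).$$
In $\varrho$, the factor of $\chi(2^ny)$ is a trigonometric series with frequencies at least $2^{n-1}$, and with coefficients of total size $O(2^{-n\beta})$. Solving $\frac12w_{xx}=-\varrho$ term by term therefore gives a $C^2$ function with
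$$|\partial_x^i\partial_y^jw|\le Cy^{2+\beta-i-j}\qquad(i+j\le2).$$

Let $\varphi'(y)=y^{\lambda-1}$ and $U=\varphi+\varphi'w$. Using $|f|\le Cy^{1+\beta}$ and $|\nabla f|\le Cy^\beta$, we find
$$\mathcal LU=y^{\lambda-1}b(y)+O(y^{\lambda+2\beta}).$$
The first term dominates near $y=0$. Fix $\delta<1/2$ small, let $0<\eta<y<\delta$, and let $\tau$ be the exit time of $Y$ from $(\eta,\delta)$. We make two choices of $\lambda$.

- For $\lambda=1-\beta-\gamma$, the function $U$ is bounded and $\mathcal LU\ge c>0$ on $\{0<y\le\delta\}$. Hence $\mathbf E\tau\le C$, uniformly in $y$ and $\eta$.
- For $\lambda=0$, we have $U=\log y+O(1)$ and $\mathcal LU\ge0$. Hence $\mathbf P(Y_\tau=\eta)\le(C+|\log y|)/|\log\eta|$, which tends to $0$ with $\eta$.

So there is $T$, independent of $y\in(0,\delta)$, such that the second coordinate $Y^h$ of the approximation satisfies
$$\liminf_{h\to0}\ \mathbf P\Big(\sup_{t\le T}Y^h_t\ge\delta/2\Big)\ge\tfrac12.$$
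A locally uniform limit of a subsequence of $\phi^h$ would be continuous in $(t,y)$, and its second coordinate would vanish at $y=0$. Letting $y\downarrow0$ contradicts the last inequality. ∎
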